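\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=3.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bs}{\backslash}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
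\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Fixed point properties beyond the rank]{Fixed point properties of higher rank lattices\\ beyond the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a lattice in a simple Lie group of real rank $r\geq 2$ has a finite orbit on every acyclic simplicial complex of dimension at most $r^2/84$. The best previous bound was $r-1$. For every lattice in $\SL_n(\R)$, cocompact or not, the least dimension of a contractible complex without finite orbits is therefore comparable to the dimension of the symmetric space. The cohomological vanishing behind the earlier bound can fail in degree $r$. We show that the subgroups for which it fails are organized by a poset of small height, and that this poset is enough to force a finite orbit.
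\end{abstract}

\maketitle

\section{Introduction}

How large must a contractible simplicial complex be if a lattice is to act on it without a finite orbit? For a group $\Gamma$, let $d(\Gamma)$ be the least dimension of such a complex.

We begin with a lattice $\Gamma<\SL_n(\R)$, $n\geq3$. Its action on the symmetric space shows that $d(\Gamma)<n(n+1)/2$. Property (T) gives $d(\Gamma)\geq 2$, and Fr\k{a}czyk and Lowe \cite{FL} proved $d(\Gamma)\geq\lfloor n/8\rfloor$ for cocompact $\Gamma$. The strongest general result so far is the following one, which settled a conjecture of Farb \cite{Farb}.

\begin{theorem}[{Bader--Bader--Bader--Sauer, \cite[Corollary 6.10]{BBBS}}]\label{thm:BBBS}
Let $G$ be a connected simple Lie group with finite center and real rank $r\geq2$, and let $\Gamma<G$ be a lattice. Every simplicial action of $\Gamma$ on an $\R$-acyclic complex of dimension less than $r$ has a finite orbit.
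\end{theorem}

So $d(\Gamma)$ lies between a linear and a quadratic function of $n$. Its value for $\SL_n(\Z)$ is asked for in \cite[Question 1.2]{BBBS}. For lattices in simple $p$-adic groups $d(\Gamma)$ equals the rank \cite[Theorem 1.16]{BBBS}, but there the rank is also the dimension of the building. For real groups the two numbers are far apart.

\begin{question}
Is $d(\Gamma)$ governed by the rank of the symmetric space or by its dimension?
\end{question}

For $\SL_n(\R)$ we show that it is the dimension, uniformly over all lattices.

\begin{theorem}\label{thm:SLn}
For every $n\geq3$ and every lattice $\Gamma<\SL_n(\R)$,
\[
\frac{n^2}{84}<d(\Gamma)<\frac{n(n+1)}{2}.
\]
\end{theorem}

Our main result is the corresponding statement for all simple Lie groups.

\begin{theorem}\label{thm:main}
Let $G$ be a connected simple Lie group with finite center and real rank $r\geq2$, and let $\Gamma<G$ be a lattice. Every simplicial action of $\Gamma$ on an $\R$-acyclic complex of dimension at most $r^2/84$ has a finite orbit.
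\end{theorem}

The complex need not be locally finite, cocompact or non-positively curved. Up to the constant, the bound is optimal in every family of groups whose symmetric spaces have dimension $O(r^2)$. This excludes only $\SO(p,q)$, $\SU(p,q)$ and $\Sp(p,q)$ with $q/p\to\infty$. We do not determine the best constant, and ours improves on Theorem~\ref{thm:BBBS} only from rank $84$ on.

The proof also gives a waist theorem for fundamental groups. For generic piecewise linear maps from compact quotients of $\SL_n(\R)/\SO(n)$ to $\R^d$, such a theorem was proved in \cite{FL} in the range $d\leq\lfloor n/8\rfloor-1$.

\begin{corollary}\label{cor:waist}
Let $G$ be a connected center-free simple Lie group of real rank $r\geq63$ with symmetric space $S$, and let $\Gamma<G$ be a torsion-free lattice. Let $f$ be a continuous map from $\Gamma\bs S$ to a metric space of covering dimension at most $r^2/84$. Then there is a point $y$ such that, for every open neighborhood $O$ of $y$, the fundamental group of some component of $f^{-1}(O)$ has image of finite index in $\Gamma$.
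\end{corollary}

Theorem~\ref{thm:BBBS} is deduced from the vanishing of $H^j(\Gamma,\ell^1(\Gamma/\Lambda))$ for $j<r$ and all subgroups $\Lambda$ of infinite index. This range cannot be enlarged. If $p<q$ and a torsion-free cocompact lattice $\Gamma<\SO^\circ(p,q)$ meets $\SO^\circ(p,q-1)$ in a lattice $\Lambda$, then the fundamental class of $\Lambda$ is dual to a non-zero class in degree $p=r$. We therefore have to understand the subgroups for which vanishing fails. The first step is that they are not Zariski dense.

\begin{theorem}\label{thm:thin}
Let $G$ and $\Gamma$ be as in Corollary~\ref{cor:waist}, and let $\Lambda<\Gamma$ be Zariski dense and of infinite index. Then $H^j(\Gamma,\R[\Gamma/\Lambda])=0$ for $j\leq r^2/84$.
\end{theorem}

We prove this by showing that $L^2(\Lambda\bs G)$ has no subrepresentation of small rank in the sense of Howe \cite{Howe} and Scaramuzzi \cite{Scaramuzzi}. Two functions of small rank whose frequencies along a unipotent subgroup are in general position must have disjoint supports, and this is incompatible with Zariski density. The second step attaches to each exceptional subgroup a canonical pair of subspaces, one of small dimension and one of small codimension. These pairs form a poset, and the stabilizer of a $p$-simplex of this poset has vanishing cohomology in degree $p$. An action without finite orbits can be pushed to this poset, where it leads to a contradiction.

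Several ideas are borrowed. Our bilinear estimate is of the kind used by Fefferman \cite{Fefferman} and C\'ordoba \cite{Cordoba}. Its use here was suggested by the level-$d$ inequalities for $\SL_n(\mathbb F_q)$ of Evra, Kindler and Lifshitz \cite{EKL}, and the appeal to Zariski density by the Gauss map of Nevo and Zimmer \cite{NZ}. We pass from growth to homology by a variant of the natural flow of Connell, McReynolds and Wang \cite{CMW1}, which builds on Kapovich \cite{Kapovich} and was applied to fixed point problems in \cite{FL}. In \cite{CMW2} it gives vanishing ranges linear in $r$, and quadratic ones for subgroups with regular limit cone. The question whether Zariski density can improve the growth bounds coming from property (T) was raised by Fr\k{a}czyk and Oh \cite{FO}.

\subsection*{The structure of the paper}
In \S\ref{sec:prelim} we define the rank of a unitary representation and relate it to the decay of matrix coefficients. The analytic core is \S\ref{sec:smallrank}, where we describe the Zariski closure of $\Lambda$ when $L^2(\Lambda\bs G)$ has a part of small rank. The poset is built in \S\ref{sec:poset}. In \S\ref{sec:vanishing} we turn decay into vanishing of cohomology; this section does not use the two preceding ones. The results above are proved in \S\ref{sec:actions}.

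\section{Preliminaries}\label{sec:prelim}

\subsection{Simple groups of large rank}\label{sub:setup}
Until \S\ref{sub:applications}, $G$ is a connected center-free simple Lie group whose restricted root system has type $A_{m-1}$, $B_m$, $C_m$, $BC_m$ or $D_m$, with $m\geq63$. Zariski closures are taken in the real algebraic group $\operatorname{Aut}(\fg)$. Let $K$ be a maximal compact subgroup, $S=G/K$, $o=eK$ and $N=\dim S$.

We identify a Cartan subspace $\fa$ with $\R^m$, or with the sum-zero hyperplane in type $A$, so that the roots are among $\pm e_i\pm e_j$, $\pm e_i$, $\pm2e_i$. The metric of $S$ is scaled to induce the standard inner product on $\fa$. Let $\mu\colon G\to\fa^+$ be the Cartan projection and $\rho$ the half sum of the positive roots, counted with multiplicity. The coordinates of $\rho$ form a decreasing arithmetic progression, which is symmetric about $0$ in type $A$ and non-negative otherwise. In both cases $\|\rho\|_1\geq\frac m2\|\rho\|_\infty$, and
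\begin{equation}\label{eq:rho}
|\rho|^2\geq\tfrac m3\|\rho\|_\infty^2,\qquad |\rho|^2\geq\tfrac12\|\rho\|_1\|\rho\|_\infty,\qquad \|\rho\|_\infty\geq\tfrac{m-1}2 .
\end{equation}
Every root $\alpha$ satisfies $\langle\alpha,\rho\rangle\leq2\|\rho\|_\infty$.

Put $H=\SL_m(\R)$. There is an algebraic homomorphism $\iota\colon H\to G$ with finite kernel which maps $\SO(m)$ into $K$, maps $e^x=\operatorname{diag}(e^{x_1},\dots,e^{x_m})$ to $\exp x$, and maps the $(i,j)$ root group of $H$ into $\exp\fg_{e_i-e_j}$. Indeed, $G$ is classical, so it is locally isomorphic either to $\SL_m(\mathbb D)$ or to a group with a Levi subgroup containing $\GL_m(\mathbb D)$, where $\mathbb D$ is $\R$, $\C$ or the quaternions. We usually suppress $\iota$.

We fix the notation
\[
s_0=\lfloor m/7\rfloor,\qquad k_s=\lfloor m/2\rfloor-s,\qquad \delta(s)=\min\{sm/12,\ sk_s/4\},
\]
where $1\leq s<\lfloor m/2\rfloor$. Since $m\geq63$, we have $k_{s_0+1}\geq 5m/14-3/2\geq m/3$ and $k_{2s_0}\geq 3m/14-1/2\geq8$. Hence
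\begin{equation}\label{eq:delta}
\delta(s_0+1)>m^2/84,\qquad \delta(s)\geq2s\quad\text{for }1\leq s\leq2s_0 .
\end{equation}

\subsection{The rank of a unitary representation}
The material in this and the next subsection goes back to \cite{Howe,Scaramuzzi,CHH}. We include proofs in the form we need.

Let $\pi$ be a unitary representation of $G$, and let $M_{a,b}$ be the space of real $a\times b$ matrices, where $a+b\leq m$. For $Y\in M_{a,b}$ let $u_Y\in H$ be the identity matrix with $Y$ added in the upper right corner. These elements form an abelian group $U_{a,b}$, and there is a projection-valued measure $E_{a,b}$ on $M_{a,b}$ with
\[
\pi(u_Y)=\int e^{2\pi i\tr(\xi^{\mathsf T}Y)}\,dE_{a,b}(\xi).
\]

\begin{lemma}\label{lem:rank}
Let $t\geq0$ and $2t+4\leq m$. The projection $P_t=E_{a,b}(\{\rank\xi\leq t\})$ is the same for all $a,b>t$, and it commutes with $\pi(G)$.
\end{lemma}

\begin{proof}
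The measure $E_{t+1,t+1}$ is the image of $E_{a,b}$ under passage to the upper right corner. For the first claim we thus need $E_{a,b}(\Omega)=0$, where $\Omega$ is the set of matrices of rank greater than $t$ whose corner of size $t+1$ is singular. For each $\xi$, the set of $c\in\SO(a)\times\SO(b)$ with $\xi\in c\Omega$ is null. By Fubini's theorem, for each vector $v$ the function
\[
c\mapsto\|E_{a,b}(c\Omega)v\|=\|E_{a,b}(\Omega)\pi(c)^{-1}v\|
\]
vanishes almost everywhere. It is continuous, so it vanishes at $c=1$.

The normalizer of $U_{a,m-a}$ in $H$ is a maximal parabolic subgroup, and its action on $M_{a,m-a}$ preserves the rank. So $P_t$ commutes with these normalizers for $a=t+1$ and $a=t+2$, and they generate $H$. It also commutes with the centralizer of $U_{t+1,t+1}$ in $G$, and hence with the centralizers of all $H$-conjugates of this group. A root $\alpha$ involves at most two coordinates. As $m\geq2t+4$, some conjugate of $U_{t+1,t+1}$ by a signed permutation involves neither of them, and so commutes with $\exp\fg_\alpha$. These sets generate $G$.
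\end{proof}

\subsection{Decay of matrix coefficients}

\begin{definition}
Let $1\leq s<\lfloor m/2\rfloor$. We say that $\pi$ has \emph{decay of order $s$} if for every $\epsilon>0$ there is $C$ such that
\[
|\langle\pi(e^x)v,v'\rangle|\leq C\exp\Bigl(\epsilon|x|-\frac s2\sum_{i=1}^{k_s}(x_i-x_{m+1-i})\Bigr)
\]
for all $\SO(m)$-invariant unit vectors $v,v'$ and all $x_1\geq\dots\geq x_m$ with sum zero.
\end{definition}

A \emph{system of imprimitivity} over a space with a group action is a projection-valued measure $E$ on that space with $\pi(h)E(\Omega)\pi(h)^{-1}=E(h\Omega)$.

\begin{lemma}\label{lem:decay}
Each of the following conditions implies that $\pi$ has decay of order $s$.
\begin{enumerate}
\item $P_{s-1}=0$.
\item $\pi|_H$ has a system of imprimitivity over the Grassmannian of subspaces of $\R^m$ of dimension $s$, or of codimension $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
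In case (2) put $a=m$. In case (1) put $a=m-s$; then $E_{a,s}$ is carried by matrices with independent columns, and we push it forward to the flags spanned by the first $1,2,\dots,s$ columns. In both cases $\pi|_{\SL_a(\R)}$ has a system of imprimitivity $E$ over a flag manifold $\SL_a(\R)/Q$. The Levi factor of $Q$ has one block of size $a-s$, together with $s$ blocks of size $1$ in case (1) and one block of size $s$ in case (2).

Let $\sigma$ be the $\SO(a)$-invariant probability measure on this manifold. For an $\SO(a)$-invariant unit vector $v$ we have $\|E(\Omega)v\|^2=\sigma(\Omega)$. For two such vectors and any finite partition $(\Omega_i)$,
\[
|\langle\pi(h)v,v'\rangle|\leq\sum_i|\langle\pi(h)E(\Omega_i)v,E(h\Omega_i)v'\rangle|\leq\sum_i\sigma(\Omega_i)^{1/2}\sigma(h\Omega_i)^{1/2}.
\]
As the partition is refined, the right side tends to the spherical function of $L^2(\SL_a(\R)/Q)$. The parameter of this function is the half sum of the positive roots of the Levi factor. Let $\nu$ be its decreasing rearrangement, and let $\rho_a=(\frac{a-1}2,\dots,\frac{1-a}2)$. The standard estimate for spherical functions \cite[Proposition 7.15]{Knapp} gives, for decreasing $y\in\R^a$ with sum zero,
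\[
|\langle\pi(e^y)v,v'\rangle|\leq C\exp\bigl(\epsilon|y|-\langle\rho_a-\nu,y\rangle\bigr).
\]
Put $k=k_s$. The first $k$ and the last $k$ coordinates of $\nu$ come from the block of size $a-s$, so there $\rho_a-\nu$ equals $s/2$ and $-s/2$ respectively. The middle coordinates of $\nu$ form a permutation of the half sum for a Levi subgroup of $\SL_{a-2k}$, which lies in the convex hull of the permutations of $\rho_{a-2k}$. Their contribution is therefore non-negative, and
\[
\langle\rho_a-\nu,y\rangle\geq\frac s2\sum_{i\leq k}(y_i-y_{a+1-i}).
\]
This proves case (2). In case (1), permute the coordinates of $x$ so that the $k$ largest and the $k$ smallest are among the first $a$. Write $e^x=e^ye^z$, where $e^y\in\SL_a(\R)$ and $e^z$ commutes with $\SL_a(\R)$, and apply the estimate to $\pi(e^z)v$ and $v'$.
\end{proof}

\section{Subrepresentations of small rank}\label{sec:smallrank}

In this section $\Lambda<G$ is discrete and $\pi$ is the representation on $L^2(\Lambda\bs G)$ by right translations. Let $\fl(\Lambda)$ be the Lie algebra of the Zariski closure of $\Lambda$. Let $\fu\subset\fg$ be the Lie algebra of $U_{s_0+1,s_0+1}$. We regard linear functionals on $\fu$ as square matrices.

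\begin{definition}
A subalgebra $\fl\subset\fg$ is \emph{large} if $\det\bigl(\xi\circ\Ad(g)|_{\fu}\bigr)=0$ for every $g\in G$ and every $\xi\in\fg^*$ vanishing on $\fl$.
\end{definition}

The main result of this section is the following.

\begin{theorem}\label{thm:smallrank}
Suppose that $\Lambda$ has infinite covolume and that $P_{s_0}\neq0$ on $L^2(\Lambda\bs G)$. Then $\fl(\Lambda)$ is a proper large subalgebra of $\fg$.
\end{theorem}

It is the conjunction of Propositions~\ref{prop:proper} and~\ref{prop:large} below.

\subsection{A bilinear estimate}
Let $R_s\subset M_{k,k}$ be the variety of matrices of rank at most $s$, and put $D=k^2$.

\begin{lemma}\label{lem:bilinear}
Let $\xi_1,\xi_2\in R_s$ satisfy $\rank(\xi_1+\xi_2)=2s$. There are compact neighborhoods $B_i$ of $\xi_i$ in $R_s$ and a constant $C$ such that, for all small $\theta>0$,
\[
\|F_1F_2\|_2^2\leq C\theta^{D-2s^2}\|F_1\|_2^2\|F_2\|_2^2
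\]
whenever $F_i\in L^2(M_{k,k})$ has Fourier transform supported in the $\theta$-neighborhood $B_i^\theta$ of $B_i$ in $M_{k,k}$.
\end{lemma}

\begin{proof}
By Plancherel's theorem and the Cauchy--Schwarz inequality applied to $\hat F_1*\hat F_2$, it is enough to show that
\begin{equation}\label{eq:overlap}
\vol\bigl(B_1^\theta\cap(\zeta-B_2^\theta)\bigr)\leq C\theta^{D-2s^2}\qquad\text{for all }\zeta .
\end{equation}
After multiplying on both sides by invertible matrices, $\xi_1=\operatorname{diag}(I_s,0,0)$ and $\xi_2=\operatorname{diag}(0,I_s,0)$. Near $\xi_i$ the variety $R_s$ is the zero set of a submersion $\phi_i$, and its tangent space at $\xi_i$ consists of the matrices supported in the union of the $i$-th block row and the $i$-th block column. The two tangent spaces meet in dimension $2s^2$. So for $\zeta=\xi_1+\xi_2$ the map $\xi\mapsto(\phi_1(\xi),\phi_2(\zeta-\xi))$ has rank $D-2s^2$ at $\xi_1$. Hence $D-2s^2$ of its components are part of a coordinate system near $\xi_1$, uniformly for $\zeta$ near $\xi_1+\xi_2$. These components are $O(\theta)$ on the set in \eqref{eq:overlap}. If the $B_i$ are small, that set is empty for all other $\zeta$.
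\end{proof}

\begin{proposition}\label{prop:disjoint}
Suppose that $\pi$ has decay of order $s$ and that $k=k_s>9s/4$. Let $B_1,B_2$ be as in Lemma~\ref{lem:bilinear}. Let $f_1,f_2\in L^2(\Lambda\bs G)$ be continuous, and suppose that for every $w\in\Lambda\bs G$ the function $Y\mapsto f_i(wu_Y)$ on $M_{k,k}$ has polynomial growth and Fourier transform supported in $B_i$. Then $f_1f_2=0$.
\end{proposition}

\begin{proof}
Otherwise choose a non-zero $h\in C_c(\Lambda\bs G)$ with $0\leq h\leq|f_1f_2|^2$. For large $T$ put
\[
A_T(w)=T^{-D}\int_{\|Y\|\leq T}h(wu_Y)\,dY,
\]
where $\|Y\|$ is the operator norm. The integral $\int A_T$ is a positive constant. We will bound $\int A_T^{1/2}$ and $\int A_T^2$, with constants independent of $T$.

Choose a Schwartz function $\omega$ on $M_{k,k}$ with $\hat\omega$ compactly supported and $|\omega|\geq1$ on the unit ball. Put
\[
F_i(Y)=f_i(wu_Y)\,\omega(Y/T),\qquad g_i(w)=T^{-D}\|F_i\|_2^2 .
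\]
Then $\int g_i=\|\omega\|_2^2\|f_i\|_2^2$. Lemma~\ref{lem:bilinear} with $\theta=O(1/T)$ gives
\[
A_T(w)\leq T^{-D}\|F_1F_2\|_2^2\leq CT^{2s^2}g_1(w)g_2(w).
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:half}
\int A_T^{1/2}\leq CT^{s^2}.
\end{equation}

Next choose a right $K$-invariant $h'\in C_c(\Lambda\bs G)$ with $h'\geq h$. Then
\[
\int A_T^2\leq CT^{-D}\int_{\|Y\|\leq2T}\langle\pi(u_Y)h',h'\rangle\,dY .
\]
Let $\sigma_1\geq\dots\geq\sigma_k$ be the singular values of $Y$. Those of $u_Y$ are $e^{\pm x_i}$, where $e^{x_i}-e^{-x_i}=\sigma_i$, together with $m-2k$ ones. By decay of order $s$, the integrand is at most $C_\epsilon T^{\epsilon}\prod_i(1+\sigma_i)^{-s}$. Under Lebesgue measure the singular values have density proportional to $\prod_{i<j}(\sigma_i^2-\sigma_j^2)\leq\prod_i\sigma_i^{2(k-i)}$. As $D=\sum_{l<k}(2l+1)$, we obtain
\[
\int A_T^2\leq C_\epsilon T^\epsilon\prod_{l=0}^{k-1}T^{-2l-1}\int_0^{2T}\frac{\sigma^{2l}\,d\sigma}{(1+\sigma)^s}\leq C'_\epsilon T^{2\epsilon}\prod_{l=0}^{k-1}T^{-\min(s,2l+1)} .
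\]
Since $\sum_{l\geq0}\max(s-2l-1,0)\leq s^2/4$, this yields
\begin{equation}\label{eq:two}
\int A_T^2\leq C'_\epsilon T^{2\epsilon-sk+s^2/4}.
\end{equation}

Finally, H\"older's inequality together with \eqref{eq:half} and \eqref{eq:two} gives
\[
\Bigl(\int A_T\Bigr)^3\leq\Bigl(\int A_T^{1/2}\Bigr)^2\int A_T^2\leq C''_\epsilon\,T^{2\epsilon-s(k-9s/4)} .
\]
For small $\epsilon$ the right side tends to $0$, a contradiction.
\end{proof}

\subsection{Zariski dense subgroups}

\begin{proposition}\label{prop:proper}
If $\Lambda$ has infinite covolume and $\fl(\Lambda)=\fg$, then $P_{s_0}=0$.
\end{proposition}

\begin{proof}
Suppose not, and let $s\leq s_0$ be minimal with $P_s\neq0$. Vectors in the range of $P_0$ are fixed by $U_{1,1}$, hence by $G$ \cite{HM}, and so they vanish. Thus $s\geq1$, and $\pi$ has decay of order $s$ by Lemma~\ref{lem:decay}. Put $k=k_s$. Since $s\leq m/7$ and $m>14$, we have $k>9s/4$.

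By Lemma~\ref{lem:rank} the range $\cH$ of $P_s$ is $G$-invariant. Let $\cH^\infty$ be its space of smooth vectors. These are smooth functions, and evaluation at a point $w$ is bounded by a Sobolev norm of fixed order, locally uniformly in $w$. Since $\Ad(u_Y)$ is polynomial in $Y$, the functions
\[
f^w(Y)=f(wu_Y),\qquad f\in\cH^\infty,\ Y\in M_{k,k},
\]
grow at most polynomially, with an exponent independent of $f$. A polynomial $q$ on $M_{k,k}$ defines an element $D_q$ of the enveloping algebra $\mathcal U(\fg_\C)$, which acts as $\int q\,dE_{k,k}$ and multiplies the Fourier transform of $f^w$ by $q$. If $q$ is a minor of size $s+1$, then $D_q$ annihilates $\cH^\infty$. So all these Fourier transforms are supported in $R_s$.

Let $w_0=\Lambda e$, and let $\Sigma\subset R_s$ be the closure of the union of the supports of the Fourier transforms of the functions $f^{w_0}$, $f\in\cH^\infty$. We claim that \emph{a polynomial $q$ vanishing on $\Sigma$ vanishes on $R_s$}.

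The Fourier transforms in question are distributions of bounded order. Hence a single power $q^n$ annihilates all of them \cite[Theorem 2.3.3]{Hormander}, and $D_q^n$ belongs to
\[
J=\{Z\in\mathcal U(\fg_\C): (Zf)(w_0)=0\text{ for all }f\in\cH^\infty\}.
\]
For $g\in G$ we have
\begin{equation}\label{eq:jets}
\bigl((\Ad(g)Z)\,\pi(g)f\bigr)(w_0)=(Zf)(w_0g).
\end{equation}
Taking $g\in\Lambda$ shows that $J$ is $\Ad(\Lambda)$-invariant. The adjoint action on $\mathcal U(\fg_\C)$ is a union of finite-dimensional algebraic representations, so by Zariski density $J$ is $\Ad(G)$-invariant. Now \eqref{eq:jets} shows that $J$ annihilates $\cH^\infty$. Therefore $q$ vanishes on the support of the spectral measure of $U_{k,k}$ on $\cH$. This support contains a matrix of rank $s$, because $P_{s-1}=0$. It is invariant under $\SL_k(\R)\times\SL_k(\R)$, which is transitive on matrices of rank $s<k$. So the support is $R_s$, and the claim follows.

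Apply the claim, one variable at a time, to the sum of the squares of the minors of size $2s$ of $\xi_1+\xi_2$. This polynomial does not vanish identically on $R_s\times R_s$, since $2s\leq k$. We find $\xi_1,\xi_2\in\Sigma$ with $\rank(\xi_1+\xi_2)=2s$. Let $B_1,B_2$ be given by Lemma~\ref{lem:bilinear}, and choose open neighborhoods $O_i$ of $\xi_i$ in $M_{k,k}$ with $O_i\cap R_s\subset B_i$. By the definition of $\Sigma$ there are $f_i'\in\cH^\infty$ and $\chi_i\in C_c^\infty(O_i)$ such that
\[
f_i(w)=\int\hat\chi_i(Y)f_i'(wu_Y)\,dY
\]
is non-zero at $w_0$. The function $f_i$ is continuous and square integrable. For every $w$, the function $f_i^w$ has polynomial growth, and its Fourier transform is $\chi_i$ times that of $(f'_i)^w$, so it is supported in $B_i$. As $f_1(w_0)f_2(w_0)\neq0$, this contradicts Proposition~\ref{prop:disjoint}.
\end{proof}

\subsection{The Zariski closure}

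\begin{proposition}\label{prop:large}
If $\fl(\Lambda)$ is not large, then $P_{s_0}=0$.
\end{proposition}

\begin{proof}
Let $L$ be the intersection of $G$ with the Zariski closure of $\Lambda$, and let $U=\exp\fu$. The stabilizer in $U$ of a point $y=Lg\in L\bs G$ is Zariski closed, so it equals $\exp\fu_y$, where $\fu_y=\fu\cap\Ad(g)^{-1}\fl(\Lambda)$. By assumption there is $\xi$ vanishing on $\fl(\Lambda)$ such that the polynomial $g\mapsto\det(\xi\circ\Ad(g)|_\fu)$ is not identically zero. So for almost every $y$ some invertible matrix $\eta(y)\in\fu^*$ vanishes on $\fu_y$. Choose $\eta(y)$ as a Borel function of the subspace $\fu_y$. It is then $U$-invariant, since $U$ is abelian.

The $U$-orbits in $L\bs G$ are locally closed, so they admit a Borel cross-section \cite[\S3.1 and Appendix A]{Zimmer}. Setting $\chi=0$ on the cross-section, we obtain a Borel function $\chi$ with
\[
\chi(yu_Y)=\chi(y)+\eta(y)(Y).
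\]
Pull $\eta$ and $\chi$ back to $\Lambda\bs G$, and let $V_\tau$ be multiplication by $e^{2\pi i\tau\chi}$. Then
\[
V_\tau^{-1}\pi(u_Y)V_\tau=e^{2\pi i\tau\eta(\cdot)(Y)}\pi(u_Y).
\]
Multiplication by functions of $\eta$ commutes with $\pi(U)$, so each $f\in L^2(\Lambda\bs G)$ has a joint spectral measure $\nu_f$ on pairs $(\zeta,\eta)$, and
\[
\|P_{s_0}V_\tau f\|^2=\nu_f\{(\zeta,\eta):\det(\zeta+\tau\eta)=0\}.
\]
For invertible $\eta$ the equation $\det(\zeta+\tau\eta)=0$ has finitely many solutions $\tau$. By Fubini's theorem, $P_{s_0}V_\tau f=0$ for almost every $\tau$. By continuity in $\tau$, $P_{s_0}f=0$.
\end{proof}

\section{The poset of large subalgebras}\label{sec:poset}

Chains of large subalgebras may be too long for our purpose. In this section we map them to a poset of small height. Put $t=2s_0$, so that $3t<m$.

\begin{lemma}\label{lem:linear}
Let $\fq$ be a proper subalgebra of $\fsl_m(\C)$, and let $\fq^\perp\subset\fsl_m(\C)$ be its orthogonal complement for the trace form. Suppose that every conjugate of every $\xi\in\fq^\perp$ has a singular lower left corner of size $s_0+1$. Then $\fq$ is reducible on $\C^m$, and every $\fq$-invariant subspace has dimension at most $t$ or codimension at most $t$.
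\end{lemma}

\begin{proof}
Let $\xi\in\fq^\perp$, and choose a maximal subspace $I$ with $\dim(I+\xi I)=2\dim I$. Then $\dim I\leq s_0$. Otherwise we could choose a basis beginning with $s_0+1$ vectors of $I$ and ending with their images, and the corner would be invertible. By maximality, $v$ and $\xi v$ are linearly dependent modulo $I+\xi I$ for every $v$. The quotient by $I+\xi I$ has dimension at least $2$, so there is a scalar $\lambda(\xi)$ with $\im(\xi-\lambda(\xi))\subset I+\xi I$. Thus
\[
\rank(\xi-\lambda(\xi))\leq t .
\]
Since $3t<m$, this inequality determines $\lambda(\xi)$, and $\lambda$ is linear.

If $W$ is $\fq$-invariant, then every $\xi$ with $\im\xi\subset W\subset\ker\xi$ lies in $\fq^\perp$. Such a $\xi$ is nilpotent, so $\lambda(\xi)=0$. Hence $\min(\dim W,\codim W)\leq t$.

For reducibility, consider the non-zero linear space $\cX=\{\xi-\lambda(\xi):\xi\in\fq^\perp\}$. It is normalized by $\exp\fq$. Following Flanders \cite{Flanders}, take $\xi_0\in\cX$ of maximal rank. Then $\cX\ker\xi_0\subset\im\xi_0$, for otherwise a small perturbation of $\xi_0$ in $\cX$ would have larger rank. So the function $e(W)=\dim W-\dim\cX W$ is positive at $\ker\xi_0$. It satisfies
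\[
e(W+W')+e(W\cap W')\geq e(W)+e(W'),
\]
so its maximizers are closed under intersection. The smallest maximizer $W$ is non-zero and invariant under $\exp\fq$. If $W=\C^m$, then $\cX W$ is a proper non-zero invariant subspace.
\end{proof}

For $\fq$ as in the lemma, the sum of two invariant subspaces of dimension at most $t$ has dimension at most $2t<m-t$, hence at most $t$. So there is a largest invariant subspace $B(\fq)$ of dimension at most $t$. Dually there is a smallest invariant subspace $A(\fq)$ of codimension at most $t$. By reducibility, $\dim B(\fq)+\codim A(\fq)\geq1$. If $\fq'\subset\fq$ both satisfy the hypothesis, then $A(\fq')\subset A(\fq)$ and $B(\fq')\supset B(\fq)$.

\begin{proposition}\label{prop:poset}
There are a poset $\cP$ of finite height with an action of $G$, and an equivariant order-reversing map $\fl\mapsto\phi_\fl$ from the proper large subalgebras of $\fg$ to $\cP$, with the following property. If a discrete subgroup $\Lambda<G$ fixes a chain $\phi_0<\dots<\phi_p$, then $L^2(\Lambda\bs G)$ has decay of order $s$ for some $s$ with $(p+1)/2\leq s\leq2s_0$.
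\end{proposition}

\begin{proof}
Let $G_\C$ be the connected adjoint group of $\fg_\C$. For a proper large subalgebra $\fl$ and $g\in G_\C$ put
\[
\fq_\fl(g)=\{Y\in\fsl_m(\C):\Ad(g)\,d\iota(Y)\in\fl_\C\}.
\]
Then $\fq_\fl(g\iota(h))=h^{-1}\fq_\fl(g)h$ for $h\in\SL_m(\C)$. The annihilator of $\fq_\fl(g)$ consists of the functionals $\xi\circ\Ad(g)\circ d\iota$ with $\xi$ vanishing on $\fl_\C$. Largeness is a polynomial identity, so it persists for complex $g$ and $\xi$. Thus $\fq_\fl(g)$ satisfies the corner condition of Lemma~\ref{lem:linear}. It is a proper subalgebra for $g$ in a non-empty Zariski open set, since otherwise $\fl$ would contain a non-zero ideal of $\fg$. On this set define
\[
\phi_\fl(g)=\bigl(A(\fq_\fl(g)),B(\fq_\fl(g))\bigr).
\]
The graph of $\phi_\fl$ is constructible, so the dimensions of the two subspaces are constant on a smaller non-empty Zariski open set. That set meets $G$ in a conull set. For $g\in G$ both subspaces are stable under complex conjugation, and we regard them as subspaces of $\R^m$.

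Let $\cP$ be the set of the Borel maps $\phi_\fl|_G$, taken up to equality almost everywhere. The group $G$ acts by left translation, and $g\phi_\fl=\phi_{\Ad(g)\fl}$. Declare $(A,B)\leq(A',B')$ if $A\supset A'$ and $B\subset B'$ almost everywhere. Then $\fl\mapsto\phi_\fl$ reverses inclusions. The almost sure value of $\dim B+\codim A$ is a strictly increasing function from $\cP$ to $\{1,\dots,2t\}$.

Suppose that $\Lambda$ fixes a chain $\phi_0<\dots<\phi_p=(A,B)$. Then $s=\max(\dim B,\codim A)$ satisfies $(p+1)/2\leq s\leq t$. Let $W$ be one of $A,B$ realizing this maximum. It is a measurable map from $\Lambda\bs G$ to a Grassmannian, and $W(gh)=h^{-1}W(g)$ for $h\in H$. Multiplication by the indicator functions of the sets $W^{-1}(\Omega)$ is a system of imprimitivity, and Lemma~\ref{lem:decay} applies.
\end{proof}

\section{Vanishing of cohomology with permutation coefficients}\label{sec:vanishing}

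The goal of this section is the following theorem.

\begin{theorem}\label{thm:vanishing}
Let $\Gamma<G$ be a torsion-free lattice and let $\Lambda\leq\Lambda'\leq\Gamma$. If $L^2(\Lambda'\bs G)$ has decay of order $s$, then $H^j(\Gamma,\R[\Gamma/\Lambda])=0$ for $0\leq j<\delta(s)$.
\end{theorem}

\subsection{From decay to growth}

\begin{lemma}\label{lem:growth}
Let $\Lambda'<G$ be discrete, suppose that $L^2(\Lambda'\bs G)$ has decay of order $s$, and let $j<\delta(s)$. There is $\eta\in(0,1)$ such that
\begin{equation}\label{eq:growth}
\eta|\rho|^2>2j\|\rho\|_\infty\qquad\text{and}\qquad\sum_{\gamma\in\Lambda'}e^{-(2-\eta)\langle\rho,\mu(\gamma)\rangle}<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Put $k=k_s$. For $x\in\fa^+$ let $\Theta(x)=\frac s2\sum_{i\leq k}(x_i-x_{m+1-i})$ in type $A$, and $\Theta(x)=\frac s2\sum_{i\leq2k}x_i$ otherwise. For a $K$-invariant vector $f$ we have
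\begin{equation}\label{eq:Gdecay}
|\langle\pi(\exp x)f,f\rangle|\leq C_\epsilon\,e^{\epsilon|x|-\Theta(x)} .
\end{equation}
In type $A$ this is the definition. In the other types, use the Weyl group to change the signs of $x_{k+1},\dots,x_{2k}$, and if necessary of $x_m$. Write the result as $y+z$, where $y$ has sum zero and $z$ is a multiple of $(1,\dots,1)$. As $\exp z$ commutes with $H$, we may apply the definition to $\pi(\exp z)f$ and $f$.

Let $\eta_0=\min\{s/(2\|\rho\|_\infty),\ sk/\|\rho\|_1\}$. We claim that $\eta_0\langle\rho,x\rangle\leq\Theta(x)$ on $\fa^+$. Express both sides in terms of the decreasing non-negative sequence $(x_i-x_{m+1-i})_{i\leq m/2}$ in type $A$, and $(|x_i|)_{i\leq m}$ otherwise. The coefficients on the left lie in $[0,s/2]$, and their sum is at most the sum of the coefficients on the right. This proves the claim. By \eqref{eq:rho} we have $\eta_0<1$ and $\eta_0|\rho|^2\geq2\delta(s)\|\rho\|_\infty$. So some $\eta\in(0,\eta_0)$ satisfies the first inequality in \eqref{eq:growth}.

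Take a non-zero, non-negative, right $K$-invariant $h\in C_c(G)$, and put $f(g)=\sum_{\gamma\in\Lambda'}h(\gamma g)$. The Haar density in Cartan coordinates is at most $Ce^{2\langle\rho,x\rangle}$. Hence \eqref{eq:Gdecay} shows that
\[
\int_Ge^{-(2-\eta)\langle\rho,\mu(g)\rangle}\langle\pi(g)f,f\rangle\,dg=\sum_{\gamma\in\Lambda'}\iint h(g)h(g')\,e^{-(2-\eta)\langle\rho,\mu(g^{-1}\gamma g')\rangle}\,dg\,dg'
\]
is finite. The right side is at least a positive multiple of the series in \eqref{eq:growth}.
\end{proof}

\subsection{A volume contracting flow}
The following variant of the natural flow of \cite{CMW1} requires no conformal density.

\begin{lemma}\label{lem:flow}
Suppose that \eqref{eq:growth} holds. There are $\kappa>0$ and a smooth $\Lambda'$-invariant vector field on $S$ of length at most $2|\rho|$ whose flow at time $\tau\geq0$ multiplies $(N-j)$-dimensional volumes by at most $e^{-\kappa\tau}$.
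\end{lemma}

\begin{proof}
Put $\psi=(2-\eta)\rho$. Let $\mathfrak n$ be the sum of the positive root spaces. Let $v\in\bigwedge^{\dim\mathfrak n}\fg$ be a vector spanning the top exterior power of $\mathfrak n$, of length one for the usual $K$-invariant norm. Define
\[
b(go)=(1-\eta/2)\log\|g^{-1}v\| .
\]
For $n\in\exp\mathfrak n$ and $x\in\fa$ we have $b(n\exp(x)o)=-\langle\psi,x\rangle$. Thus $b$ is a multiple of a Busemann function, with $|\nabla b|=|\psi|$. The eigenvalues of $\Hess b$ are $0$ and the numbers $\langle\alpha,\psi\rangle$, where $\alpha$ runs through the positive roots with multiplicity. So for every tangent subspace $\Pi$ of codimension $j$,
\begin{equation}\label{eq:hess}
\tr_\Pi\Hess b\geq2\langle\rho,\psi\rangle-2j(2-\eta)\|\rho\|_\infty=|\psi|^2+\kappa,
\end{equation}
where $\kappa=(2-\eta)(\eta|\rho|^2-2j\|\rho\|_\infty)>0$.

Let $F(y)=\log\int_Ke^{b(cy)}\,dc$. At each point, $dF$ is a weighted average of the differentials of the functions $b\circ c$. Likewise, $\Hess F$ is the weighted average of their Hessians plus a covariance term, which is positive semidefinite. Hence $|\nabla F|\leq|\psi|$, and $F$ satisfies \eqref{eq:hess}. For $u_0=e^{-F}$ this gives
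\begin{equation}\label{eq:super}
|\nabla u_0|\leq|\psi|u_0,\qquad \tr_\Pi\Hess u_0\leq-\kappa u_0 .
\end{equation}

The span $W$ of $Kv$ is $G$-invariant. By compactness and homogeneity there is $c_0>0$ with $\int_K\|Zcv\|^{1-\eta/2}dc\geq c_0\|Z\|^{1-\eta/2}$ for all $Z\in\operatorname{End}(W)$. The norm of $g^{-1}$ on $W$ is at least $e^{2\langle\rho,\mu(g)\rangle}$. Therefore
\[
u_0(go)\leq c_0^{-1}e^{-\langle\psi,\mu(g)\rangle}.
\]
Moreover, a transitive group of isometries preserves $b$ up to additive constants. So each covariant derivative of $e^b$ is bounded by a multiple of $e^b$, and the same then holds for $e^F$ and for $u_0$. By \eqref{eq:growth}, the series $u=\sum_{\gamma\in\Lambda'}u_0\circ\gamma$ converges locally uniformly with all derivatives. Its sum satisfies \eqref{eq:super}.

The field $V=\nabla\log u$ is $\Lambda'$-invariant and has length at most $|\psi|$, so it is complete. The logarithmic rate of change of volume along $\Pi$ is
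\[
\tr_\Pi\nabla V=\frac{\tr_\Pi\Hess u}{u}-\frac{|du|_\Pi|^2}{u^2}\leq-\kappa .\qedhere
\]
\end{proof}

\subsection{The cusps}
For non-uniform lattices we must push the boundary of a chain deep into the cusps at only polynomial cost.

\begin{lemma}\label{lem:cusps}
Let $\Gamma<G$ be a torsion-free lattice. There are a $\Gamma$-invariant $1$-Lipschitz function $\ell\colon S\to[0,\infty)$ and a continuous family of $\Gamma$-equivariant maps $\Phi_t\colon S\to S$, $t\geq0$, such that:
\begin{enumerate}
\item $S_0=\ell^{-1}(0)$ is a $\Gamma$-cocompact submanifold with corners of codimension $0$;
\item $\Phi_1$ is the identity, each $\Phi_t$ is the identity on $S_0$, and $\ell\circ\Phi_t=t\ell$;
\item $\Phi_t$ is $t$-Lipschitz for $t\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Gamma$ is cocompact, take $\ell=0$. Otherwise $\Gamma$ is arithmetic \cite{Margulis}, and we use the tiling theorem of Saper \cite{Saper}; see also \cite{Leuzinger}. It provides a $\Gamma$-invariant cocompact submanifold with corners $S_0\subset S$ of codimension $0$ whose closed faces $\partial^PS_0$ are indexed by the rational parabolic subgroups $P$. The face $\partial^PS_0$ lies in a level set of the horospherical coordinate $S\to\fa_P$. Together with $S_0$, the closed tiles
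\[
S_P=\{\exp(x)\circ y:\ y\in\partial^PS_0,\ x\in\fa_P^+\}
\]
form a locally finite cover of $S$ and meet along common faces. Here $\fa_P^+$ is the closed dominant cone and $\circ$ is the geodesic action of Borel and Serre \cite{BS}.

On $S_P$ put $\ell(\exp(x)\circ y)=|x|$ and $\Phi_t(\exp(x)\circ y)=\exp(tx)\circ y$. These definitions agree on overlaps, and (1) and (2) are clear. On a tile, $x$ is a $1$-Lipschitz function of the point, being a translate of the horospherical coordinate. The orbits of the geodesic action are flats. The geodesic action of a fixed element of $\exp\fa_P^+$ moves all points the same distance along asymptotic rays, so it is $1$-Lipschitz. As $\Phi_t$ moves a point by the geodesic action of $\exp((t-1)x)$, it is $t$-Lipschitz on each tile for $t\geq1$. The Lipschitz bounds for $\ell$ and $\Phi_t$ pass from the tiles to $S$, since $S$ is geodesic.
\end{proof}

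In particular $S_0$ is contractible, and $\Gamma\bs S_0$ is a compact classifying space.

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Put $M=\Lambda\bs S$, $M_0=\Lambda\bs S_0$ and $q=N-j$. The manifold $M$ is oriented, so duality gives
\[
H^j(\Gamma,\R[\Gamma/\Lambda])\cong H^j_c(M_0;\R)\cong H_q(M,M\setminus M_0;\R).
\]
Represent a class in the last group by a finite smooth chain $z$, and choose $c\in(0,1]$ with $\ell\geq c$ on $\partial z$. The flow $\Psi_\tau$ given by Lemmas~\ref{lem:growth} and~\ref{lem:flow} descends to $M$. Put
\[
t=(2|\rho|\tau+2)/c,\qquad z_\tau=\Psi_\tau\Phi_t(z).
\]
The boundary of $\Phi_t(z)$ lies in $\{\ell\geq2|\rho|\tau+2\}$, so it stays in $\{\ell\geq2\}$ under the flow up to time $\tau$. Thus $z_\tau$ represents the same class as $z$. The $q$-dimensional measure of its support is at most $Ct^qe^{-\kappa\tau}$, which tends to $0$ as $\tau\to\infty$.

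Fix a smooth triangulation of $\Gamma\bs S$ by simplices of diameter less than $1$, and lift it to $M$. Let $M_1$ be the subcomplex of simplices disjoint from $M_0$; it contains $\partial z_\tau$. The remaining simplices have finitely many isometry types. We apply the deformation argument of Federer and Fleming \cite{FF} in these simplices only. Radial projections from suitable interior points push the support of $z_\tau$ out of those of dimension greater than $q$, and multiply its $q$-dimensional measure by at most a constant independent of $\tau$. For large $\tau$ the result misses an interior point of each $q$-simplex outside $M_1$, and one more projection pushes it into $M^{(q-1)}\cup M_1$. So our class comes from $H_q(M^{(q-1)}\cup M_1,M_1;\R)=0$.
\end{proof}

\section{Actions on simplicial complexes}\label{sec:actions}

\subsection{Setup}
Let $\Gamma<G$ be a torsion-free lattice and $X$ a finite-dimensional simplicial $\Gamma$-complex. After a barycentric subdivision, the stabilizer $\Gamma_\sigma$ of each simplex $\sigma$ fixes it pointwise. The real chain group $C_p(X)$ is then a direct sum of modules $\R[\Gamma/\Gamma_\sigma]$. Place $C_p(X)$ in cohomological degree $-p$. The augmentation induces a map on hypercohomology
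\[
\mathbb H^0(\Gamma,C_*(X))\longrightarrow H^0(\Gamma,\R)=\R .
\]
We call $X$ \emph{essential} if this map is onto. Singular chains may be used instead, so the notion makes sense for any $\Gamma$-space. Every $\R$-acyclic $\Gamma$-space is essential. So is the target of an equivariant continuous map from an essential space.

The next lemma is a relative version of the argument of \cite[\S6.2]{BBBS}, with finitely supported chains.

\begin{lemma}\label{lem:essential}
Let $X$ be essential and let $X'\subset X$ be an invariant subcomplex. Suppose that $H^p(\Gamma,\R[\Gamma/\Gamma_\sigma])=0$ for every $p\geq0$ and every $p$-simplex $\sigma$ not in $X'$. Then $X'$ is essential, and in particular non-empty.
\end{lemma}

\begin{proof}
Since $\Gamma$ has a compact classifying space, its cohomology commutes with direct sums. So $H^p(\Gamma,C_p(X,X'))=0$ for all $p$. These groups are the terms of total degree $0$ in the spectral sequence of the finite skeletal filtration, hence $\mathbb H^0(\Gamma,C_*(X,X'))=0$. By the long exact sequence, $\mathbb H^0(\Gamma,C_*(X'))\to\mathbb H^0(\Gamma,C_*(X))$ is onto.
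\end{proof}

\begin{theorem}\label{thm:essential}
Let $G$ be as in \S\ref{sub:setup} and let $\Gamma<G$ be a torsion-free lattice. Every essential simplicial $\Gamma$-complex of dimension at most $m^2/84$ has a finite orbit.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:essential}}
Suppose that $X$ is a counterexample, so that every stabilizer has infinite index. Call a subgroup of $\Gamma$ \emph{small} if it is contained in a subgroup $\Lambda'\leq\Gamma$ such that $P_{s_0}=0$ on $L^2(\Lambda'\bs G)$. By Lemma~\ref{lem:decay}, this representation has decay of order $s_0+1$. Theorem~\ref{thm:vanishing} and \eqref{eq:delta} therefore give
\begin{equation}\label{eq:small}
H^j(\Gamma,\R[\Gamma/\Lambda])=0\qquad\text{for $\Lambda$ small and }j\leq m^2/84 .
\end{equation}
Subgroups and conjugates of small groups are small. Hence the simplices whose stabilizers are not small form an invariant subcomplex $X'$. By \eqref{eq:small} and Lemma~\ref{lem:essential}, $X'$ is essential.

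Let $\sigma$ be a simplex of $X'$. Then $\Gamma_\sigma$ has infinite covolume and $P_{s_0}\neq0$ on $L^2(\Gamma_\sigma\bs G)$. By Theorem~\ref{thm:smallrank}, $\fl(\Gamma_\sigma)$ is a proper large subalgebra. With the notation of Proposition~\ref{prop:poset}, the assignment
\[
\sigma\longmapsto\phi_{\fl(\Gamma_\sigma)}
\]
is an equivariant order-preserving map from the face poset of $X'$ to $\cP$. It induces an equivariant map from $X'$ to the order complex $|\cP|$. So $|\cP|$ is essential.

Now let $\Lambda\leq\Gamma$ be the stabilizer of a $p$-simplex of $|\cP|$. By Proposition~\ref{prop:poset}, $L^2(\Lambda\bs G)$ has decay of order $s$ for some $s$ with $(p+1)/2\leq s\leq2s_0$. By \eqref{eq:delta} we have $\delta(s)\geq2s>p$, so $H^p(\Gamma,\R[\Gamma/\Lambda])=0$ by Theorem~\ref{thm:vanishing}. Thus Lemma~\ref{lem:essential} applies to the empty subcomplex of the finite-dimensional complex $|\cP|$. This is a contradiction.\qed

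\subsection{Geometric applications}\label{sub:applications}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:SLn}]
For $r\leq62$ we have $r^2/84<r$, and for $3\leq n\leq62$ we have $n^2/84<n-1$. These cases are covered by Theorem~\ref{thm:BBBS}. In the remaining cases the adjoint group is as in \S\ref{sub:setup}, with $m\geq r$ in general and $m=n$ for $\SL_n(\R)$.

Let $\Gamma$ act on an $\R$-acyclic complex $X$ of dimension at most $m^2/84$, and let $Z$ be the intersection of $\Gamma$ with the center of $G$. After two barycentric subdivisions, $X/Z$ is a simplicial complex of the same dimension. It is $\R$-acyclic because $Z$ is finite. By Selberg's lemma, $\Gamma/Z$ has a torsion-free subgroup of finite index. This subgroup has a finite orbit on $X/Z$ by Theorem~\ref{thm:essential}, so $\Gamma$ has a finite orbit on $X$.

The upper bound in Theorem~\ref{thm:SLn} is given by an invariant triangulation of $\SL_n(\R)/\SO(n)$.
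\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
The group $\Lambda$ is small by Proposition~\ref{prop:proper}, and \eqref{eq:small} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:waist}]
Suppose that every point of the target has an open neighborhood for which the conclusion fails. Refine these neighborhoods to a locally finite open cover of multiplicity at most $\lfloor r^2/84\rfloor+1$. The components of the preimages of its members in $S$ form a $\Gamma$-invariant open cover, whose nerve $X$ has dimension at most $r^2/84$. The stabilizer of a vertex is, up to conjugacy, the image of the fundamental group of the corresponding component in $\Gamma\bs S$, so it has infinite index. A partition of unity gives an equivariant map $S\to X$. Thus $X$ is essential and has no finite orbit, contradicting Theorem~\ref{thm:essential}.
\end{proof}

\end{document}
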